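# Exact helicity jump at the critical temperature of the planar rotator model with nonmagnetic impurities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the two-dimensional planar rotator model with a quenched concentration $\rho$ of vacancies. For every $\rho$ below the percolation limit, we prove that the helicity modulus is continuous up to the Berezinskii-Kosterlitz-Thouless temperature $T_c(\rho)$, equals exactly $2T_c/\pi$ there, and vanishes above it. Dilution therefore moves the transition without changing the universal jump. The main step is a nonperturbative proof that vortices are irrelevant whenever the renormalized stiffness exceeds $2/\pi$.

## I. Introduction

The planar rotator (PR) model describes superfluid films, Josephson-junction arrays and easy-plane magnets. In two dimensions it has no magnetized phase, but vortex pairs dissociate at a Berezinskii-Kosterlitz-Thouless (BKT) transition. Nelson and Kosterlitz [1] predicted that the helicity modulus $\Upsilon$ then drops to zero from the value $2T/\pi$.

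Real samples contain vacancies. Leonel *et al.* [2] assumed that the jump keeps this value under dilution. They located $T_c(\rho)$ by intersecting simulated helicity curves with the line $2T/\pi$, and reported that it vanishes at $\rho\approx0.3$. Later simulations [3] moved this point to the percolation limit $1-p_c\approx0.41$, where $p_c$ is the site threshold.

Dario and Garban [4] proved that an algebraic phase exists for every $\rho<1-p_c$. Dario, van Engelenburg and Garban [5] treated the dual height functions, and Pei [6] proved that the boundary of the algebraic phase is locally Lipschitz in $\rho$. These results do not determine the stiffness at the transition.

Without disorder, Lammers [7] proved a gap between the two phases of the height function. Recent OpenAI preprints [8] obtain the universal critical coefficient for the pure discrete Gaussian and PR models. We do not use those results.

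Our goal is to prove the exact jump at every dilution, however close to the percolation limit. Section II describes the model and the tools, and Section III states the results. Sections IV and V study the large-scale fluctuations and their screening. Section VI treats the vortices, and Section VII is a summary.

## II. Background

### A. Model and helicity modulus

We set $J=k_B=1$, $\beta=1/T$ and
$$H=-\sum_{\langle ij\rangle}\sigma_i\sigma_j\cos(\theta_i-\theta_j).$$
The $\sigma_i\in\{0,1\}$ are independent, with $\mathbb P(\sigma_i=0)=\rho$. We write $\mathbb E$ for the average over samples.

In a square of $L\times L$ plaquettes, fix the perimeter angles to $\theta_i=\Delta x_i/L$. The helicity modulus is $\Upsilon_L=\partial^2F/\partial\Delta^2$ at $\Delta=0$, where $F$ is the free energy. It is normalized by area, not by the number of magnetic sites.

Expand $e^{J\cos\theta}=\sum_nI_n(J)e^{in\theta}$ and integrate out the angles. This gives integer heights $h$ on the plaquettes, which we now call sites, with weight
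$$w(h)=\prod_eI_{\nabla_eh}(J_e),\qquad J_e=\beta\sigma_i\sigma_j .$$
Here $e$ crosses the bond $ij$. The heights have *free* boundary conditions and are taken modulo integer constants. Then
$$K_L:=\beta\Upsilon_L=\Big\langle\Big(L^{-1}\sum_{e\ \rm vertical}\nabla_eh\Big)^2\Big\rangle .$$

We also use tori and *pinned* boxes $\Lambda$, whose boundary heights are zero. Averages in the latter are written $\langle\cdot\rangle_\Lambda$. A *mass* $1/t$ at $x$ is a factor $e^{-h_x^2/2t}$. Models with only pins and masses are called *simple*.

A general *model* may also contain real variables and a factor $e^{-q/2}$, where $q\ge0$ is a quadratic form, possibly infinite off a subspace. To *stiffen* a model is to increase $q$, add an edge or lower a coupling $J_e$. Statements modulo constants follow by letting a small mass vanish.

We write $\bar h_b$ for the average of $h$ over a square $b$. Constants $c,C$ are uniform for bounded $\beta$.

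### B. Correlation inequalities

The next lemma uses Ginibre's duplication [9]. Parts (a)–(c) are versions of known inequalities [10–12].

**Lemma 1.** Let $X,Z$ be linear forms and $M(X)=\langle e^X\rangle$.

(a) Stiffening lowers $\langle X^2\rangle$ and $M(X)$, and raises $\langle\cos X\rangle\ge0$. Moreover,
$$M(A\cdot\nabla h)\le e^{\beta\sum_e(\cosh A_e-1)},\qquad M(X)\le e^{\frac12\sup X^2/q}.\tag1$$

(b) We have $M(X)^2M(Z)^2\le M(X+Z)M(X-Z)$. The same inequality holds for $p/p(0)$, where $p$ is the density of any linear image of the variables. Consequently,
$$\log M(X)\ge\tfrac12\langle X^2\rangle,\qquad \frac{p(x)}{p(0)}\le e^{-a\cdot x}\int p(z)e^{a\cdot z}dz.\tag2$$

(c) The modulus of $\langle e^{iX}\rangle$ conditioned on an affine subspace is at most its value on the parallel linear subspace.

(d) Let a prime denote a model with added edges, and a subscript $X$ denote tilting by $e^X$. Then
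$$|\langle Z\rangle_X-\langle Z\rangle'_X|\le\frac{M(2X)^{1/2}}{M(X)M'(X)}\big(\langle Z^2\rangle-\langle Z^2\rangle'\big)^{1/2}.$$

*Proof.* Take independent copies $z,z'$ and put $u=z+z'$, $v=z-z'$. The function $I_n(J)$ counts $\pm1$ walks of displacement $n$, with weight $(J/2)^N/N!$ for $N$ steps. Interleave the two walks on an edge into $k=N+N'$ steps. Each step changes the gradients $(u_e,v_e)$ by one of four equally weighted vectors $(\pm1,\pm1)$. Also $q(z)+q(z')=(q(u)+q(v))/2$.

Let $\mathcal C$ record the numbers $k$ and the parities of the integer coordinates of $u$. Given $\mathcal C$, the fields $u,v$ are independent, identically distributed and symmetric. Every positive semidefinite kernel in $(u,v)$ therefore has nonnegative mean.

(a) For $F=X^2$, $\cosh X$ or $-\cos X$, the difference $F(z)-F(z')$ has the form $f(u)f(v)$. Gaussian and Bessel factors $\Phi$ are positive definite functions. Hence $(F(z)-F(z'))\Phi(\frac{u-v}2)$ has nonnegative mean, which is monotonicity under multiplication by $\Phi$.

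The conditional mean of $N-N'$ is $u_ev_e/k$, so
$$\partial_{J_e}\langle F\rangle=\frac1{2J_e}\big\langle(F(z)-F(z'))\,u_ev_e/k\big\rangle\ge0.\tag3$$
Also $\langle\cos2X\rangle=\langle\cos X(u)\cos X(v)\rangle\ge0$.

The first bound in (1) follows by comparison with independent edge variables. For the second, write $q=q_0+X^2/s$. Then $e^{-s/2}M(X)=p(s)/p(0)$, where $p$ is the density of $X$ plus Gaussian noise of variance $s$ in the model with $q_0$. Its Fourier transform is nonnegative, so $p(s)\le p(0)$.

(b) Write $M(X)M(Z)$, or $p(x)p(z)$, in the variables $u,v$, and apply Cauchy-Schwarz in $\mathcal C$. Iterating $M(2X)\ge M(X)^4$ gives the first part of (2). For the second, integrate over $z$ the bound
$$2p(x)p(z)\le p(0)\big[p(x+z)e^{a\cdot z}+p(x-z)e^{-a\cdot z}\big].$$

(c) Restrict $z$ to the affine subspace and $z'$ to the linear one. Then $u,v$ are still conditionally independent and identically distributed. With $g=\langle e^{iX(u)/2}\mid\mathcal C\rangle$, the two averages are $\langle g^2\rangle$ and $\langle|g|^2\rangle$.

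(d) Let $\Phi$ be the added factor. The kernel $M(X+Z)M'(X-Z)-M(X-Z)M'(X+Z)$ is a positive multiple of $\langle\sinh X(u)\sinh Z(v)\,\Phi(z')\rangle$. It is thus positive semidefinite in $(X,Z)$. Apply Cauchy-Schwarz to $(X,\epsilon Z)$ and let $\epsilon\to0$. ∎

### C. Sign clusters

Since $I_n$ is log-concave in $n$, simple models and their linear tilts satisfy the FKG inequality.

We use sign clusters, as in [7,13]. Using independent uniform variables, open each edge $xz$ with $h_xh_z>0$ with probability $1-I_{h_x+h_z}/I_{h_x-h_z}$. By log-concavity, positive clusters grow when $h$ increases. For $X=a\cdot h$ and a cluster $\gamma$, put $X(\gamma)=\sum_{x\in\gamma}a_xh_x$. We say that $\gamma$ *visits* a square if it meets the square and has diameter at least its side.

**Lemma 2.** The following hold in a simple model.

(a) The cluster signs are independent and uniform. Thus $\langle XZ\rangle=\langle\sum_\gamma X(\gamma)Z(\gamma)\rangle$, and $\langle(\sum_\gamma X(\gamma)^2)^p\rangle\le\langle|X|^{2p}\rangle$ for $p\ge1$.

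(b) Given the clusters of a fixed set of sites, the remaining law is a mixture of models with those clusters pinned to zero and the adjacent couplings lowered. Hence, for $X$ supported in $\Lambda$,
$$0\le\langle X^2\rangle-\langle X^2\rangle_\Lambda\le\Big\langle\sum_{\gamma\cap\partial\Lambda\ne\emptyset}X(\gamma)^2\Big\rangle.\tag4$$

(c) Given the cluster $\gamma_x$ of $x$, if it visits $b$, then $\exp|\bar h_b-\bar h_b(\gamma_x)|$ has mean at most a constant $C_0$.

(d) Call $b$ *rough* if $\langle\max(\bar h_b,0)\rangle\ge C_0+1$. Let $G(\gamma_x)\ge0$ be increasing in $h$, and zero unless $\gamma_x$ is positive and visits $b$. If $b$ is rough, then $\langle G\,\bar h_b(\gamma_x)\rangle\ge\langle G\rangle$.

*Proof.* A closed edge has weight $I_{|h_x|+|h_z|}$, which gives (a). Part (b) follows from Lemma 1(a) and the first-passage identity
$$I_{a+|n|}(J)=\int_0^J\frac asI_a(s)I_n(J-s)\,ds,\qquad a\ge1.$$

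For (c), let $b$ have side $\ell$. The cluster meets at least $\ell$ rows or $\ell$ columns of the threefold dilate of $b$. Send current $1/\ell$ from the cluster along each of these lines, spreading it uniformly. By the Poincaré inequality, a further flow of bounded energy carries it to the uniform distribution on $b$. Apply (1) to the total flow.

For (d), FKG and (c) give
$$(C_0+1)\langle G\rangle\le\langle G\max(\bar h_b,0)\rangle\le\langle G\,\bar h_b(\gamma_x)\rangle+C_0\langle G\rangle.\qquad∎$$

### D. The effective action

As is usual in renormalization group treatments [14], we smooth the heights with Gaussian noise. Define $S_t(0)=0$ and
$$e^{-S_t(\phi)}\propto\sum_hw(h)e^{-\|h-\phi\|^2/2t},\qquad\Sigma_t=\nabla^2S_t(0).$$
The Hessian of $S_t$ is $1/t-\mathrm{Cov}_\phi/t^2$, where $\mathrm{Cov}_\phi$ is the covariance of $h$ in this sum. By FKG its off-diagonal entries are nonpositive. Lemma 1 gives
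$$0\le S_t(\phi)\le\tfrac12\Sigma_t(\phi,\phi),\qquad\nabla^2S_t(\phi)\le\Sigma_t.\tag5$$

Let $t<t'$. Since $e^{-S_{t'}}$ is a Gaussian convolution of $e^{-S_t}$, (5) implies $\Sigma_{t'}\le\Sigma_t$. Now apply the Cramér-Rao inequality to the density proportional to $e^{-S_t(\phi)-\|\phi\|^2/2(t'-t)}$. At mass $1/t'$, with $t'=\infty$ allowed, it gives
$$\langle(a\cdot h)^2\rangle+t\|a\|^2\ge\frac{(a\cdot\psi)^2}{\Sigma_t(\psi,\psi)+\|\psi\|^2/(t'-t)}.\tag6$$
Finally, at mass $1/t$,
$$\Sigma_t(\psi,\psi)=\Sigma_t(1,\psi^2)+\mathcal D(\psi),\qquad\mathcal D(\psi)=\frac1{2t^2}\sum_{x,z}\langle h_xh_z\rangle(\psi_x-\psi_z)^2.\tag7$$
The first term describes unpaired vortices and the second describes the stiffness.

## III. Exact results

**Theorem.** Let $0\le\rho<1-p_c$. For each $T>0$, $\Upsilon_L$ converges in probability to a constant $\Upsilon(T)$. There is a temperature $T_c(\rho)\in(0,\infty)$ with the following properties.

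1. For $T>T_c$, $\Upsilon(T)=0$, and $\mathbb E\langle\cos(\theta_0-\theta_x)\rangle$ decays faster than any power of $|x|$.
2. On $(0,T_c]$, the ratio $\Upsilon(T)/T$ is continuous and strictly decreasing.
3. At the transition,
$$\lim_{T\uparrow T_c}\frac{\Upsilon(T)}T=\frac{\Upsilon(T_c)}{T_c}=\frac2\pi .$$

We begin with a subadditivity argument of the kind used in homogenization. For a bounded, piecewise continuous vector field $A$ of compact support, put $X_L(A)=L^{-1}\sum_eA(e/L)\cdot\nabla_eh$.

**Lemma 3.** $K_L$ converges in probability to a constant $K(\beta)\le\beta$. Rectangles of fixed shape give the same limit per unit area. The function $K$ is nondecreasing and right-continuous, and it is strictly increasing where it is positive. For fixed $A$, fixed $\epsilon>0$ and large $L$, with probability at least $1-e^{-cL^2}$,
$$\log M(sX_L(A))\le\tfrac12s^2\big(K\|A\|_2^2+\epsilon\big),\qquad|s|\le1/\epsilon.\tag8$$
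This holds for the free model and all its stiffenings.

*Proof.* Cut the domain into free squares of side $\ell$, and bound the omitted edges by (1). Lemma 1(a) gives
$$(\mathbb EK_L)^{1/2}\le(\mathbb EK_\ell)^{1/2}+C\ell^{-1/2}+C(\ell/L)^{1/2}.$$
Hence $\mathbb EK_L\to K$, with $K^{1/2}=\inf_\ell[(\mathbb EK_\ell)^{1/2}+C\ell^{-1/2}]$. So $K$ is nondecreasing and upper semicontinuous, and therefore right-continuous. Tiling rectangles by squares, and conversely, identifies the limit for rectangles.

For (8), separate the omitted edges by Hölder's inequality and factorize over the squares. Expand each factor to second order, and apply Hoeffding's inequality to the variances, which are bounded and finitely dependent. The upper bound (8) and convergence of the mean give convergence in probability.

In (3), $\langle k\rangle\le2J_e$, since a bond cosine is at most one. Cauchy-Schwarz gives $\partial_{J_e}\langle X^2\rangle\ge\langle X\nabla_eh\rangle^2/J_e^2$. Summing over edges gives $\partial_\beta K_L\ge K_L^2/\beta^2$, so $1/K-1/\beta$ is nonincreasing. ∎

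We say that $A$ *saturates* if $\langle X_L(A)^2\rangle\to K\|A\|_2^2$. By (8) and (1), the saturating fields form a closed linear space. By (2), their limit is Gaussian.

The theorem rests on two propositions. The second is the main step.

**Proposition 4.** If $K(\beta)>0$, then $K(\beta)\ge2/\pi$.

**Proposition 5.** If $K(\beta_0)>2/\pi$, then $K$ is left-continuous at $\beta_0$.

*Proof of the theorem.* Suppose $K=0$. On each square contour of radius $2^i<|x|/2$, lock the spins to a common angle. By Ginibre's inequality, the spin correlation is at most a product of factors $p_i(1)/p_i(0)\le1$. Here $p_i$ is the law of the net integer current across the $i$th annulus.

This current has the form $X_{2^i}(A)$. The bound (8) applies, because its proof needs heights only inside small squares. By (2), the factors tend to zero in probability. Alternate annuli are independent, so the averaged correlation decays faster than any power.

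For $\rho<1-p_c$ and large $\beta$, the averaged correlation is at least $c/|x|$ [4, Theorem 1.3 and the remark following it]. Thus $\beta_c=\inf\{\beta:K>0\}$ is finite. Proposition 4 and $K\le\beta$ show that $\beta_c>0$. Right-continuity gives $K(\beta_c)\ge2/\pi$, and strict inequality would contradict Proposition 5. For $\beta>\beta_c$ we have $K>2/\pi$, so $K$ is continuous there. ∎

## IV. Large-scale fluctuations

In this section $\beta$ is fixed and $K>0$. The *free field* is the Gaussian field with weight $\exp(-\frac1{2K}\int|\nabla h|^2)$.

### A. Free squares

**Lemma 6.** In free squares of side $L=2^j$, consider the averages of $h$ over a fixed dyadic grid, modulo integer constants. Their law converges in probability to that for the Neumann free field plus an independent uniform constant.

*Proof.* It suffices to identify subsequential limits, along samples for which the conclusions of Lemma 3 hold.

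*Tilts.* In such a limit, $\mathcal X(A)=\frac K2\|A\|_2^2-\log M(X(A))$ is nonnegative. It vanishes on constant fields $v$. By Lemma 1(b), $s\mapsto\mathcal X(A+sv)$ is concave, so it is constant. Hence tilting by $e^{X(v)/K}$ translates the gradient field by $v$. Equivalently, the field is a Gaussian linear tilt plus an independent remainder. The same holds in rectangles.

*The constant mode.* Let $a$ be a dyadic step function with $\sum a\in2\pi\mathbb Z\setminus\{0\}$. Place copies $a_1,a_2$ in the end squares of an $mL\times L$ rectangle. The tilt contributes an independent Gaussian of variance at least $cm$ to $(a_1-a_2)\cdot h$.

Cutting out the end squares lowers $\langle\cos((a_1-a_2)\cdot h)\rangle$, and their samples are independent. Therefore $(\mathbb E\langle\cos(a\cdot h)\rangle)^2\le e^{-cm}+o(1)$ in the free square. Since $m$ is arbitrary, the constant mode becomes uniform and independent.

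*Fisher information.* Let $t=\tau L^2$ and $\phi=h+\sqrt t\,\xi$, with $\xi$ standard white noise. Take $\phi$ modulo integer constants. Its Fisher information for translation by $\psi$ is $\mathcal I(\psi)=\langle\nabla^2S_t(\phi)(\psi,\psi)\rangle$. We claim that, for $\psi=v\cdot x/L-d$,
$$\limsup\mathcal I(\psi)\le|v|^2/K.\tag9$$

Let $P$ project on functions constant on a $k\times k$ grid. We first show that $h+\sqrt t\xi$ and $Ph+\sqrt t\xi$ are close in total variation as $k\to\infty$, uniformly in $L$.

Choose the representative of $h$ with mean $\bar h\in[0,1)$. By (1), the covariance of $h-\bar h$ is at most $\beta(-\Delta)^{-1}$. The minimal flow with divergence $(h-\bar h)/t$ therefore has mean energy at most $C/\tau^2$. Restrict to the event $G$ that this energy is at most a large constant.

Consider the two restricted densities relative to pure noise. With $h'$ an independent copy, their squared $L^2$ distance is
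$$\big\langle1_G1_{G'}\big(e^{h\cdot h'/t}-e^{Ph\cdot h'/t}\big)\big\rangle\le\big\langle1_{G'}e^{2h\cdot h'/t}\big\rangle^{1/2}\big\langle\big((1-P)h\cdot h'/t\big)^2\big\rangle^{1/2}.$$
The first factor is bounded by (1). The second is at most $C/(k\tau)$, by the covariance bound and the Poincaré inequality. This proves closeness.

Next apply this with half of the noise. Fisher information is the squared norm of a conditional expectation of one Gaussian component of the other half. It is thus continuous in total variation, uniformly in the dimension. We may therefore replace $h$ by $Ph$ and pass to the finite-dimensional limit.

In that limit, translation by $P\psi$ has score $\langle X(v)/K\mid P\phi\rangle$, whose variance is at most $|v|^2/K$. The remaining contribution $\|(1-P)\psi\|^2/t$ vanishes as $k\to\infty$. This proves (9).

*Folding.* The off-diagonal entries of $\nabla^2S_t$ are nonpositive, so $\mathcal I(|\psi|)\le\mathcal I(\psi)$. For smooth compactly supported $A$, the Cramér-Rao inequality now gives
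$$\langle X(A)^2\rangle+O(\tau)\ge K\,(A,\nabla|\psi|)^2/|v|^2 .$$
Let $\tau\to0$ and then $A\to\nabla|\psi|$. This shows that $\nabla|\psi|$ saturates. The closed span of the functions $|v\cdot x-d|$ contains all plane waves, so every gradient saturates. ∎

### B. Pinned squares

For a square $b$, let $E(b)$ be the mean square deviation of its four quarter averages from $\bar h_b$. Let $e_*$ be its mean for the free field in the plane.

**Lemma 7.** Let $b$ have side $2^j$, and let $\Lambda$ be the concentric pinned box of side $2^{j+l}$.

(a) Let $q$ be a positive definite form in the averages over a fixed dyadic grid of $b$. Let $X$ be linear in these averages, with variance $v_q$ under the planar free field weighted by $e^{-q/2}$. For every $\epsilon>0$ and all large $l$, the pinned model weighted by $e^{-q/2}$ satisfies $\langle X^2\rangle\ge v_q-\epsilon$, with probability tending to one as $j\to\infty$.

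(b) $\liminf_j\mathbb E\langle E(b)\rangle_\Lambda\ge e_*-Ce^{-cl^{1/3}}$.

*Proof.* Take $l=n^3$ and work in the free square of twice the side of $\Lambda$. Sum its law over integer shifts. This gives an infinite measure $\mu$, under which every unit interval of values of a block average has measure one. Call a cluster *outer* if it is not contained in the interior of $\Lambda$, and put $\Theta=\sum_{\rm outer}\bar h_b(\gamma)^2$.

For dyadic dilates $b',b''$ of $b$ inside $\Lambda/8$, we claim that
$$\mu\big(\Theta\wedge1;\ \bar h_{b'}\le-n,\ \bar h_{b''}\ge n\big)\le Ce^{-n}.\tag{10}$$
Weight each positive outer cluster by $\bar h_b(\gamma)^2\wedge1$. Let $\varpi$ be the resulting measure on $m=\bar h_{b'}(\gamma)\ge0$.

Given such a cluster, Lemma 2(c) shows that, with probability at least $1/2$, both $|\bar h_{b'}-m|$ and the sum of $\bar h_b(\gamma')^2$ over the other clusters are bounded by a constant. Thus $\varpi([i,i+1])\le C$ for all $i$. Using Lemma 2(c) again, positive clusters contribute at most $C\int e^{-n-m}d\varpi$ to (10). Negative clusters are treated with $b''$.

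Let $\mathcal A=\{\Theta\le e^{-n/2}\}$. On $\mathcal A$, given the unsigned outer clusters, $\bar h_b$ has second moment at most $Cn^3$. Hence $\mu(\mathcal A)\le Cn^{3/2}$.

(a) Put $G=e^{-q/2}$, and let first $j$ and then $n$ tend to infinity. By Lemma 6, $\mu(G)$ has a positive limit and $\mu(GX^2)/\mu(G)\to v_q$.

Under the weighted Gaussian limit, the averages over the $n^3$ scales, divided by $n^{3/2}$, approach a Brownian motion in finite-dimensional law. They therefore pass both $n$ and $-n$ with probability tending to one. Summing (10) over pairs of scales gives $\mu(G(1+X^2);\mathcal A^c)\to0$. In particular, $\mu(\mathcal A)\ge c$.

On $\mathcal A$, erase the outer clusters. Both $G$ and $GX^2$ are Lipschitz, so their integrals change by at most $Ce^{-n/4}\mu(\mathcal A)$. The remaining field is a mixture of stiffenings of the pinned box. Lemma 1(a) proves (a).

(b) Let $k=\lfloor n/10\rfloor$, and let $\bar E$ be the average of $E$ over the $4^k$ subsquares of $b$. In the Gaussian limit its mean is at least $e_*$. Its variance is at most $C4^{-k}$, since the flows representing different subsquares have disjoint supports. Thus $\bar E<e_*-2^{-k/2}$ has probability at most $C2^{-k}$.

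Split according to whether $|\bar h_b|\le2^{k/2}$. This shows that the intersection of the last event with $\mathcal A$ has $\mu$-measure at most $C2^{-k/2}$. On $\mathcal A$, outer clusters contribute at most $4^{k+1}\Theta\le C2^{-k}$ to the conditional mean of $\bar E$. Consequently $\langle\bar E\rangle_\Lambda\ge e_*-C2^{-k/2}$.

Finally, enlarge $\Lambda$ to a box centered on each subsquare and use stationarity. ∎

### C. Adding a mass

From now on $\sqrt t$ is an integer, and $h(g)=t^{-1}\sum_xg(x/\sqrt t)h_x$.

Call a sequence $t\to\infty$ *$\kappa$-fluctuating* if there are simple models, with mass $1/t$ on boxes of side much larger than $\sqrt t$, in which
$$\langle h(g)^2\rangle\ge\big(g,(1-\Delta/\kappa)^{-1}g\big)-o(1)\tag{11}$$
in probability, for every compactly supported test function $g$. The inverse temperature may vary boundedly along the sequence. By (1), it is enough to check a dense set of $g$.

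**Lemma 8.** There is a $K$-fluctuating sequence at the fixed inverse temperature $\beta$.

*Proof.* We write $\mathrm{Av}_j$ for the upper Cesàro limit. Relative entropy controls differences of variances, by Pinsker's inequality and (1).

*A weak mass.* Let $u_j$ be the disorder mean of $\langle h_x^2\rangle$, averaged over a pinned box of side $2^j$ with mass $4^{-j-N}$. Lemma 1 shows that $u_j$ is nondecreasing and at most $Cj$.

Integrate the derivative of the free energy with respect to the mass. The mean relative entropy of this model with respect to the massless box is then at most
$$4^{-N}\sum_{i\ge1}4^{1-i}(u_{j+i}-u_j).$$
By telescoping, its $\mathrm{Av}_j$ is at most $C4^{-N}$.

Let $e_i(m)$ be $\mathbb E\langle E(b)\rangle$ for a square of side $2^i$, at uniform mass $m$, in the limit of large pinned boxes. By (8), $\limsup_ie_i(0)\le e_*$. Use Lemma 7(b) and the entropy bound in a box of side about $2^{i+l/2}$. This gives
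$$\mathrm{Av}_i\big[e_i(0)-e_i(4^{-i-l})\big]\le Ce^{-cl^{1/3}}.\tag{12}$$

*The full mass.* Put $m=1/t=4^{-j}$. Fix a dyadic square $b$ of side $n2^j$ and finitely many step test functions on it. Let $P$ average over squares of side $2^{j-k}$. Split the mass term on $b$ into
$$q=m\|Ph\|_b^2,\qquad q'=m\|(1-P)h\|_b^2.$$

With $q$ alone, Lemma 7(a) gives (11) up to an arbitrarily small error. Add a uniform mass $4^{-j-N}$. For large $N$, the resulting error is small in $\mathrm{Av}_j$, because $e^{-q/2}\le1$ and its mean is bounded below by Jensen's inequality. Enlarging the pinned box only increases the variances.

Now add $q'$. The relative entropy of this step is at most the decrease in the mean of $q'/2$. By Lemma 1(a), its disorder mean is at most
$$n^2\sum_{i\le j-k}\big[e_i(4^{-j-N})-e_i(4^{1-j})\big].$$
Telescope in $j$ and use (12). The $\mathrm{Av}_j$ of this sum is at most $Cn^2\sum_{l\ge k-1}e^{-cl^{1/3}}$, uniformly in $N$.

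Choose first $k$, then the box in Lemma 7(a), and then $N$. All errors are small for infinitely many $j$. Lower the total mass on $b$ to $m$, and take a diagonal sequence. ∎

## V. Screening

Lengths are now measured in units of $\sqrt t$. Let $\Lambda_m(b)$ be the box of radius $m$ around a unit square $b$.

Call $t$ *screened*, with constants $c,C$, if for each $m$ the following holds outside a set of samples of probability $Ce^{-cm}$. In every simple model that has mass $1/t$ and all its edges in $\Lambda_m(b)$, with no interior pins there,
$$0\le\langle h(g)^2\rangle-\langle h(g)^2\rangle_{\Lambda_m(b)}\le Ce^{-cm}\qquad\text{for all }|g|\le1_b.\tag{13}$$
The difference of the two covariances is positive semidefinite. So (13) also controls $\langle h(g)h(g')\rangle$ by Cauchy-Schwarz.

### A. Exponential decay

**Lemma 9.** All large terms of a $\kappa$-fluctuating sequence are screened. The constants depend only on $\kappa$ and an upper bound on $\beta$. For each such $t$, the property persists under small changes of $\beta$.

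*Proof.* Call squares of side $\ell$ *small*. By (11), their averages have variance at least $c\log(1/\ell)$. By (1), their fourth moments are at most $C\log^2(1/\ell)$. Fix $\ell$ so small that half this variance bound already implies roughness.

*Step 1: (11) holds in pinned boxes.* Fix $g\ge0$ and a large $R$. With probability tending to one, all small squares within distance $R$ are rough. A cluster running from the support of $g$ to distance $R$ visits at least $cR$ of them. Apply Lemma 2(d) with $G=h_x1_{\{\gamma_x>0\text{ visits }b\}}$, and sum over $x$ and $b$. This gives
$$cR\,\Big\langle\sum_{\gamma\ \text{reaching}\ R}|h(g)(\gamma)|\Big\rangle\le\ell^{-2}\langle h(g)h(g_R)\rangle.$$
Here $g_R$ is a smooth cutoff at scale $R$, equal to one on these squares.

The form $\|g\|_2^2-\langle h(g)^2\rangle$ is nonnegative. By (11) it is asymptotically at most $\|\nabla g\|_2^2/\kappa$, which is bounded at $g_R$. The right side of the last display is therefore bounded uniformly in $R$.

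Interpolate with the moment bound of Lemma 2(a). The sum of $h(g)(\gamma)^2$ over these clusters has mean $O(R^{-2/3})$. By (4), (11) holds in large pinned boxes up to an arbitrarily small error.

*Step 2: good squares.* Given $\epsilon>0$, Step 1 and positivity of covariances give a side $w'$ with the following property. With probability tending to one, a pinned *medium* square $U$ of that side satisfies $\langle h(1_U)^2\rangle_U>(1-\epsilon)|U|$.

Use nested grids of sides $\ell,w',w$. Call a square of side $3w$ *good* if its medium squares have this property, and its small squares exceed the roughness variance bound in pinned boxes of radius $w$. For large fixed $w$, this is a finitely dependent event whose probability tends to one. It is defined by strict inequalities, so it persists under small changes of $\beta$.

The usual Peierls count now applies. Outside probability $Ce^{-cm}$, there are at most $C_1^k$ sets $\Gamma$, each a union of $k\ge cm$ disjoint good squares, with the following property. Every cluster from $b$ to $\partial\Lambda_m(b)$ *crosses* some $\Gamma$, meaning that it joins the central $w$-square to the boundary in each of the $k$ squares. The constant $C_1$ is absolute.

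*Step 3: the cost of crossing.* It suffices to take $X=h(1_b)$. Weight the positive clusters crossing $\Gamma$ by $X(\gamma)^2$. Let $\varpi$ be the total weight, and let $\bar N\ge kw/\ell$ be the weighted mean number of small squares of $\Gamma$ that they meet.

Put $Z=h(1_\Gamma)$. Apply Lemma 2(d) to $h_xX(\gamma_x)$ times the indicator of crossing $\Gamma$ and visiting a given small square. It shows that the weighted mean of $Z(\gamma)$ is at least $\ell^2\bar N$.

We estimate the weighted integral of $e^{sZ}$ in two ways. For a lower bound, condition on $\gamma$ and pin the boundaries of the medium squares that it misses. Then use (2) and Jensen's inequality. For an upper bound, use Hölder's inequality, Lemma 2(a) and (1). The result is
$$\varpi\exp\Big[s\ell^2\bar N+\frac{s^2}2(1-\epsilon)\big(|\Gamma|-w'^2\bar N\big)\Big]\le C_\epsilon\exp\frac{s^2|\Gamma|}{2(1-\epsilon)}.$$
Since $|\Gamma|=9w^2k$, for $0<s\le\ell^2/w'^2$ we obtain
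$$\varpi\le C_\epsilon\exp\big[k\big(-\tfrac12\ell sw+18\epsilon s^2w^2\big)\big].$$

Fix the product $sw$ so that $\frac12\ell sw\ge\log C_1+2$. Then choose $\epsilon\le1/(18s^2w^2)$, then $w'$, and finally $w$ large. The sum over $\Gamma$ is at most $Ce^{-k}$, and (4) gives (13). ∎

### B. Fugacity and stiffness

Let $Q_t(x)=\lim_\Lambda\mathbb E\langle h_0h_x\rangle_\Lambda\ge0$ at mass $1/t$, with $x$ in lattice units. Define
$$y_t=1-\frac1t\sum_xQ_t(x),\qquad D_t=\frac1{4t^2}\sum_x|x|^2Q_t(x).$$
These play the roles of the vortex fugacity and the inverse stiffness.

**Lemma 10.** Along the sequence of Lemma 8, $y_t\to0$ and $\limsup D_t\le1/K$. If $t<t'$ are screened, then
$$D_{t'}\le D_t+C\sqrt{y_t\,t'/t}.\tag{14}$$

*Proof.* The weights $Q_t(x)/t$ form a subprobability measure in $x/\sqrt t$. By (13), it has uniform exponential tails. By (11) and (13), any limit has Fourier transform at least $(1+|k|^2/K)^{-1}$. Expanding at $k=0$ gives the first assertion.

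Now take the averaged Fourier transform of $\Sigma_{t'}\le\Sigma_t$. The bounds $x^2/2-x^4/24\le1-\cos x\le x^2/2$ and square symmetry give
$$D_{t'}|k|^2-Ct'|k|^4\le y_t/t+D_t|k|^2.$$
Optimizing over $k$ proves (14). ∎

### C. Proof of Proposition 4

Take the free strip $[-R_0,R+R_0]\times[0,1]$, scaled by $L$. Pin its top and bottom rows over $[0,R]$. Let $L=m\sqrt t$, with $t$ as in Lemma 8 and $m\to\infty$ so slowly that $m^2y_t\to0$.

We first identify the limit. Place the two pinned segments in the plane, and let $\psi$ be a test function vanishing near them. By (13) and Lemma 10, $\mathbb E\Sigma_t(\psi,\psi)\le\|\nabla\psi\|_2^2/K+o(1)$. By (6) with $a=-\Delta\psi$ and $t'=\infty$, the field $\nabla\psi$ saturates.

Cut along the boundary of the strip. The total variance increases, while each piece obeys (8). So each piece saturates. The strip therefore converges to the free field with mixed boundary conditions.

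Let $b,b'$ be its two end squares. The mixed Green function gives $\lim\langle\bar h_b\bar h_{b'}\rangle\ge ce^{-\pi R}$. By Lemma 2(a) and Hölder's inequality, a positive cluster joins $b$ to $b'$ with probability at least $c_\epsilon e^{-(1+\epsilon)\pi R}$.

Next consider the sign clusters of $h-1$, regarding each pinned segment as one site. By Lemma 2(c), the event that a cluster of a segment meets $b$ and that $\bar h_b\ge n$ has probability at most $Ce^{-n}$. For large fixed $R_0$, the limiting variance of $\bar h_b$ is large. Hence these clusters miss $b$ with probability at least $1/4$, and likewise for $b'$.

All three events are increasing. By planarity, on their intersection the two segments lie in different clusters of $h-1$. Reflect the upper cluster. This shows that the probability of different clusters equals $p(2)/p(0)$, where $p$ is the law of the common height of the upper segment when that height is left free.

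This height is $X_L(A)$, with $A=(0,1/R)$ between the segments. By (2) and (8), $p(2)/p(0)\le e^{-2R/K}+o(1)$. FKG now gives
$$\tfrac1{16}c_\epsilon e^{-(1+\epsilon)\pi R}\le e^{-2R/K}.$$
Let $R\to\infty$ and then $\epsilon\to0$. ∎

## VI. Vortices in the presence of impurities

Fix $\beta_0$ with $K=K(\beta_0)>2/\pi$, and use the screening constants for $\kappa=K/2$.

Choose $B$ large and a smooth profile $\chi$, equal to one for $|x|\le1$ and zero for $|x|\ge B/2$. Put $\alpha=\|\nabla\chi\|_2^2/K$. A nearly logarithmic profile has $\|\nabla\chi\|_2^2\sim2\pi/\log B$. Since $\pi K>2$, we can arrange that
$$e^{-2\pi^2/\alpha}<B^{-2-3\delta}\tag{15}$$
for some $\delta\in(0,1/2)$. Fix an integer $n_0\ge20/\delta$.

**Lemma 11.** There is $\eta>0$ such that the following holds for all large integers $r$, with $\lambda=r^{n_0}$, uniformly in $t$ and in $\beta\le\beta_0$. Suppose that $t$ is screened and
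$$y_t\le\lambda^{-100},\qquad D_t\le(1+\eta)/K.$$
Then $t'=\lambda^2t$ is screened and $y_{t'}\le\lambda^{-100-\delta}$.

*Proof.* Work on the torus of side $\lambda r$, in units of $\sqrt t$, with single-valued heights. An error is *negligible* if it is smaller than every power of $1/r$. We omit such errors from the formulas. Put
$$r_0=\lceil\log^2r\rceil,\quad H=r^{1/10},\quad S=S_t,\quad\Sigma=\Sigma_t,\quad Y=\Sigma(1,1).$$
Screening gives $\mathbb EY=\lambda^2r^2y_t\le\lambda^{-97}$.

The function $s\mapsto S(\phi+s)$ has period one, and its second derivative is at most $Y$ by (5). Hence, for every $\phi$,
$$|S(\phi+s)-S(\phi)|\le Y.\tag{16}$$

Let $V$ be the space of continuous functions that are bilinear on the cells of a grid of spacing $r$. Take all radii $R_i=r^2B^i\le\lambda/r$, indexed by $1\le i\le I$. Around any given unit square, let $\chi_i\in V$ interpolate $\chi(\cdot/R_i)$. Its spatial mean $\bar\chi_i$ tends to zero. Put $\tilde\chi_i=\chi_i-\bar\chi_i$.

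**Step 1: typical samples.** Outside negligible probability, (13) holds at every unit square for all $r_0\le m\le r$. We may then replace covariances by their values in pinned boxes of radius $r_0$. In particular, for $|g|\le1_b$, the quantity $\Sigma(1,g)$ is a function of the vacancies in $\Lambda_{r_0}(b)$, bounded by $Cr_0^2$.

Let $\psi$ be a fixed smooth profile at a scale $R\ge r^2$, or its interpolant. After the same replacement, $\mathcal D(\psi)$ is a sum of $O(R^2)$ terms of size $r_0^C/R^2$, with dependence range $Cr_0$. Hoeffding's inequality gives, outside negligible probability,
$$\mathcal D(\psi)\le(D_t+o(1))\|\nabla\psi\|_2^2.\tag{17}$$
By Cauchy-Schwarz, we also have
$$|\Sigma(1,g)|\le\lambda r\sqrt Y\,\|g\|_\infty.\tag{18}$$

Use (17) and (18) with $R=\lambda$ in (6) and (7). They show that any sequence of values $t'$ with $r\to\infty$ is $K/2$-fluctuating. By Lemma 9, $t'$ is screened for large $r$.

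Next apply (2) to $e^{-S}$, with $a=-\tau\Delta[\chi(\cdot/R_i)]/K$, and use (8) at $\beta_0$. Outside negligible probability, for all centers and all $i$,
$$S(\tau\chi_i)\ge\tfrac12\alpha\tau^2-\eta\quad(|\tau|\le1/\eta),\qquad\mathcal D(\chi_i)\le(1+2\eta)\alpha.\tag{19}$$
We call a sample *typical* if it has all these properties.

**Step 2: locality of the action.** Suppose that a typical sample satisfies
$$|\Sigma(1,g)|\le r_0^5\|g\|_\infty\quad\text{for all }g.\tag{20}$$
Let $\phi\in V$ with $|\phi|\le3H$, and let $0\le g\le1_b$. Define $\phi^\pm$ to equal $\phi$ on $\Lambda_r(b)$ and to interpolate to $\pm3H$ outside $\Lambda_{2r}(b)$. By FKG, the mean of $h(g)$ in the background $\phi$ lies between its means in the backgrounds $\phi^\pm$.

By (5), (7) and (20), $S(\phi^\pm)\le H^2r_0^C$. Cut out $\Lambda_r(b)$ and apply Lemma 1(d) with $X=\phi^\pm\cdot h/t$. The prefactor is at most $e^{2S(\phi^\pm)}$. The variance difference is at most $Ce^{-cr}$ by (13).

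Both extreme means therefore agree, up to negligible error, with the mean in the free box $\Lambda_r(b)$. Since $\nabla S=(\phi-\langle h\rangle_\phi)/t$, we obtain the following property.

> **(L)** For fields in $V$ bounded by $3H$, the increment $S(\phi+\psi)-S(\phi)$ depends, up to negligible error, only on the fields and vacancies within distance $2r$ of the support of $\psi$.

**Step 3: reduction to Fourier coefficients.** Write $\phi=s+\zeta$, with $s\in[0,1)$ and $\zeta\in V$ of mean zero. Define
$$d\nu\propto e^{-S(s+\zeta)-\|\zeta\|^2/2(t'-t)}ds\,d\zeta,\qquad f_n=\nu(e^{2\pi ins})\ge0.$$

Adding noise of variance $t'-t$ only along $V$ produces mass $1/t'$ on $V$ and $1/t$ on $V^\perp$. This is stiffer than uniform mass $1/t'$. Its partition function at constant background $s$ is the density of $s$ under $\nu$, convolved with a Gaussian of variance at least $1/(2r^2)$. Differentiating twice gives
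$$Y':=\Sigma_{t'}(1,1)\le\sum_n4\pi^2n^2f_ne^{-\pi^2n^2/r^2}\le Cr^3\sup_{n\ne0}f_n.\tag{21}$$

Each nodal value of $\zeta$ equals $a\cdot\phi$, where $a$ is a bounded weighted cell average minus the torus average. This $a$ is the divergence of a bounded flow of energy $O(\log\lambda)$. Remove the Gaussian factor and the constraint $\phi\in V$. Lemma 1(a) gives $\nu(e^{\pm a\cdot\phi})\le\lambda^C$. Hence $\nu(\|\zeta\|_\infty>H/4)$ is negligible.

**Step 4: the cost of one vortex.** Suppose that the sample is typical and $Y\le\lambda^{-10}$. Then (20) holds by (18). Consider the probability density on $\mathbb R^I$ proportional to
$$\exp\Big[-S\Big(\sum_i\tau_i\tilde\chi_i\Big)-\tfrac\epsilon2|\tau|^2\Big].$$
Let $\varphi(\omega)$ be the characteristic function of $\sigma=\sum_i(1-\bar\chi_i)\tau_i$. We claim that, for small fixed $\epsilon$ and $\eta$,
$$|\varphi(\omega)|\le\vartheta:=Cr^9\lambda^{-2-2\delta}\qquad\text{for }|\omega|\ge2\pi-\epsilon.\tag{22}$$

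The region where some $|\tau_i|>\sqrt H$ has negligible weight. Elsewhere, write $\chi_{k+1}=1-(1-\chi_{k+1})$. The support of $1-\chi_{k+1}$ is far from those of $\chi_1,\dots,\chi_k$. Using (16) and (L) successively, we find
$$S\Big(\sum_i\tau_i\tilde\chi_i\Big)=\sum_iS(\tau_i\chi_i)+O(IY).$$

The density thus factorizes, up to an error $O(IY)$. By (5), (18) and (19), each factor is close in total variation to a Gaussian of variance $1/(\alpha+\epsilon)$. The distance tends to zero with $\eta$.

Choose first $\epsilon$ and then $\eta$. By (15), each factor has Fourier transform at most $B^{-2-2\delta}$ in modulus at frequencies $|\omega|\ge2\pi-2\epsilon$. Since $B^I\ge\lambda/(Br^3)$, this proves (22).

The Gaussian factor in $\nu$ is weaker than the one just used, because $\|\sum_i\tau_i\tilde\chi_i\|^2/(t'-t)\le\epsilon|\tau|^2$. By Lemma 1(a,c), (22) therefore also holds for $\nu$ conditioned on any affine slice parallel to the $\tilde\chi_i$.

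**Step 5: summing over positions.** Keep $Y\le\lambda^{-10}$, and put
$$W(\phi)=S(\phi)-\int_0^1S(\phi+s)\,ds.$$
Then $|W|\le Y$, and $e^Wd\nu$ is invariant under shifts of $s$.

Let $k$ be a fixed smooth probability density, rescaled to have support in $[-H/4,H/4]$. Define
$$\mathcal KF(\phi)=\int k(u)e^{2\pi inu}F(\phi+u)\,du.$$
Expanding $e^{-W}$ and using shift invariance gives, for $n\ne0$,
$$f_n=-\nu\big(e^{2\pi ins}\,\mathcal KW\big)+O(Y^2).\tag{23}$$

Switch on the nodal values of $\phi$ one at a time. By (L), for $|\phi|\le H$,
$$W(\phi)=W(0)+\sum_b\Delta_b(\phi).$$
Here $\Delta_b$ is the increment at node $b$, computed with all nodal values farther than $10r$ from $b$ set to zero. We set $\Delta_b=0$ if a retained value exceeds $H$ in modulus.

These terms satisfy
$$\sum_b\sup|\Delta_b|\le CY.\tag{24}$$
Indeed, $\sup|\Delta_b|\le2\sup|W(\psi_b)-W(0)|$, where $\psi_b$ ranges over such local fields. Split the nodes into boundedly many well-separated classes, and split each class by the sign of the extremal increment. Within a class, (L) shows that the increments add up to $W(\sum_b\psi_b)-W(0)$. Its modulus is at most $2Y$.

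Now condition $\nu$ on a slice parallel to the $\tilde\chi_i$ centered at $b$. On this slice $s$ is fixed. The term $\Delta_b$ is a function of $\sigma$ alone, supported in an interval of length $2H$.

The Fourier transform of $\mathcal K\Delta_b$ in $\sigma$ therefore has $L^1$ norm at most $C\sup|\Delta_b|$. All but a negligible part lies at frequencies $|\omega|\ge2\pi-\epsilon$. The constant $\mathcal K1$ is also negligible. Combining (22)–(24), we obtain
$$f_n\le C\vartheta Y.\tag{25}$$

**Step 6: exceptional arrangements of vacancies.** Samples with $Y>\lambda^{-10}$ are rare, but they could dominate $\mathbb EY$. We show that (25) also holds for almost all of them.

Write $Y=\sum_bm_b$, where $m_b=\Sigma(1,1_b)$ and there are at most $\lambda^3$ unit squares. Replace each $m_b$ by its local version from Step 1. If $Y>\lambda^{-10}$, then $|m_b|>\lambda^{-14}$ for some $b$. Since $m_b^2\le Y$, this has probability at most $C\lambda^{-69}$ for a given $b$.

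Resample the vacancies within distance $2r_0$ of $b$, and denote the new quantities by $S^b,Y^b$. The new sample has the original law and is independent of the local $m_b$. Also $\mathbb P(Y^b>\lambda^{-20})\le\lambda^{-77}$.

Outside probability $C\lambda^{-143}$, we may therefore assume that both samples are typical and that $Y^b\le\lambda^{-20}$. Only $O(r_0^2)$ local terms differ between them, so the original sample also satisfies (20).

Stiffen $\nu$ by restricting $\zeta$ to the span of the $\tilde\chi_i$ centered at $b$, with Gaussian factor $e^{-\epsilon|\tau|^2/2}$. This raises $f_n$. The field is now constant near the resampled region. By (L) and (16), outside negligible tails,
$$S\Big(s+\sum_i\tau_i\tilde\chi_i\Big)=S^b\Big(\sum_i\tau_i\tilde\chi_i\Big)+U(s+\sigma)+O(\lambda^{-20}).$$
Here $U(u)$ is the value of $S$ on the constant field $u$. It is periodic and lies in $[0,Y]$.

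Integration over $s$ gives a normalized Fourier coefficient of $e^{-U}$, of modulus at most $\min(1,CY)$. The remaining integral is bounded by (22) for the resampled action. Since $\lambda^{-20}\le\lambda^{-10}Y$, this proves (25) again.

**Step 7: averaging.** We always have $Y'\le r^2$. Screening at $t'$, together with (21) and (25), gives
$$r^2y_{t'}=\mathbb EY'\le Cr^{12}\lambda^{-2-2\delta}\,\mathbb EY+Cr^2\lambda^{-143}.$$
Since $\mathbb EY\le r^2\lambda^{-98}$ and $\lambda^\delta\ge r^{20}$, the lemma follows. ∎

*Proof of Proposition 5.* Take $\eta$ arbitrarily small and $r$ large. By Lemmas 8–10, there is a screened $t$ at $\beta_0$ with
$$y_t<\lambda^{-100},\qquad D_t<(1+\eta/2)/K.$$
Screening persists near $\beta_0$. By (13), $y_t$ and $D_t$ are uniform limits there of finite-volume quantities, so they are continuous. The same conditions therefore hold for all $\beta<\beta_0$ close enough to $\beta_0$.

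At such a $\beta$, apply Lemma 11 repeatedly, replacing $(t,r)$ by $(\lambda^2t,2r)$. The condition on $y_t$ is preserved because $\lambda^{-\delta}\le2^{-100n_0}$. By (14), each step increases $D_t$ by at most $C\lambda^{-49}$. These increments sum to less than $\eta/(2K)$ if the initial $r$ is large. So the iteration never stops.

Along the iteration, use (17) and (18) in (6), with $t'=\infty$, a smooth $\psi$ at scale $\lambda$, and $a=-\Delta\psi$. This gives, in probability,
$$\langle(\nabla\psi\cdot\nabla h)^2\rangle\ge\frac K{1+\eta}\|\nabla\psi\|_2^2-o(1).$$
Comparison with (8) at $\beta$ yields $K(\beta)\ge K(\beta_0)/(1+\eta)$. ∎

## VII. Summary

We have proved that the helicity modulus of the diluted PR model reaches the line $2T/\pi$ continuously at the transition and then drops to zero. This holds at every vacancy concentration below the percolation limit. The criterion assumed in [2] is therefore exact for the infinite-volume modulus defined here, although the critical dilution is $1-p_c$ rather than $0.3$.

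The argument needs neither weak disorder nor a small bare vortex fugacity. It applies without change to bond dilution, and hence to classical Josephson arrays with missing junctions.

We defined the modulus by twisting fixed boundary spins. We have not treated the periodic estimator used in simulations, which also receives a small contribution from winding sectors. Nor have we proved the exponent $1/4$ or the essential singularity of the correlation length in the presence of impurities.
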